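\documentclass[12pt]{amsart}
\usepackage{mathtools,amssymb,hyperref,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\W}{\mathcal W}
\newcommand{\Qb}{\overline{\mathbb Q}}

\title{Convexity, Difference Sets, and the Product Formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a polynomial of degree at least two which takes different values at different critical points, for instance any quadratic, any cubic, or any power $x^k$. We prove that
\[
|A-A|\,|f(A)-f(A)|\gg |A|^{3-\eps}
\]
for every finite $A\subset\mathbb C$. The exponent $3$ is optimal. For real $f$ and $A$ we deduce that
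\[
\max\{|A+A-A|,\ |f(A)+f(A)-f(A)|\}\gg |A|^{\frac32+\frac1{5100}},
\]
which solves a problem of Roche-Newton and Wong for these functions.
\end{abstract}

\maketitle

\section{Introduction}

We first fix some conventions. The expressions $X\ll Y$, $Y\gg X$ and $X=O(Y)$ mean that $|X|\le CY$, where $C$ may depend on the polynomial $f$ and the parameter $\eps$, but on nothing else. Logarithms are natural and $\log^+=\max\{0,\log\}$. The set $A$ is always finite, $mA$ is its $m$-fold sum set, and $A^k$ is the set of its $k$th powers.

A strictly convex function should not map one additively structured set to another. Elekes, Nathanson and Ruzsa \cite{ENR} made this quantitative, using incidence geometry to show that
\begin{equation}\label{ENR}
|A\pm A|\,|f(A)\pm f(A)|\gg |A|^{5/2}
\end{equation}
for all $A\subset\mathbb R$ and all strictly convex $f$. An arithmetic progression shows that the exponent cannot exceed $3$.

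The exponent $3$ is known if a third variable is allowed. The squeezing argument of Ruzsa, Shakan, Solymosi and Szemer\'edi \cite{RSSS} was developed by Hanson, Roche-Newton and Rudnev \cite{HRR} and by Bradshaw \cite{Br} into the bound
\begin{equation}\label{three}
|A+A-A|\,|f(A)+f(A)-f(A)|\gg |A|^3,
\end{equation}
and the energy estimate of Cushman, Demeter and Wu \cite{CDW} gives $|3A||3f(A)|\gg|A|^{3-\eps}$.

\subsection{Two Variables}

Much less is known for the original problem. Stevens and Warren \cite{SW} proved that $\max\{|A-A|,|f(A)-f(A)|\}\gg|A|^{13/10-\eps}$. The later work of Bloom \cite{Bl} and Zhi \cite{Zhi} improves this exponent in the fourth decimal place. Our main result gives the optimal form of \eqref{ENR} for differences, for a large class of polynomials.

Call $f\in\mathbb C[X]$ \emph{critically injective} if it has degree at least two and takes distinct values at distinct zeros of $f'$. Every quadratic, every cubic and every power $X^k$ with $k\ge2$ has this property, as does a generic polynomial of each degree.

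\begin{theorem}\label{main}
Let $f$ be critically injective and let $\eps>0$. For any $A\subset\mathbb C$,
\[
|A-A|\,|f(A)-f(A)|\gg |A|^{3-\eps}.
\]
In particular, $|A-A|\,|A^k-A^k|\gg|A|^{3-\eps}$ for every $k\ge2$.
\end{theorem}

So the third variable in \eqref{three} is essentially unnecessary for these functions, and the exponent $13/10$ above becomes $3/2$. The $\eps$ cannot be removed, since $|A^2-A^2|=o(n^2)$ when $A=\{1,\dots,n\}$.

\subsection{Beyond the Exponent 3/2}

Roche-Newton and Wong \cite{RW} asked whether the larger of the two factors in \eqref{three} must have size at least $|A|^{3/2+c}$. They obtained such a bound when the three sets $A$, $A^2$ and $A^3$ are considered together, and they singled out $f(x)=x^2$ as a case which was open for any number of variables. Kokkinos and Roche-Newton \cite{KR} pointed out that Jarn\'ik's construction rules out a positive answer for general convex functions. Building on \cite{R}, they also proved that
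\begin{equation}\label{KR}
\max\{|16A|,|16f(A)|\}\gg|A|^{\frac32+\frac1{162}}
\end{equation}
for all $A\subset\mathbb R$ and all real polynomials $f$ of degree at least two. Theorem \ref{main} reduces the number of variables from sixteen to the three of the original question.

\begin{theorem}\label{second}
Let $f\in\mathbb R[X]$ be critically injective. For any $A\subset\mathbb R$,
\[
\max\{|A+A-A|,\ |f(A)+f(A)-f(A)|\}\gg|A|^{\frac32+\frac1{5100}}.
\]
\end{theorem}

\section{The Product Formula}\label{sec:tool}

Squeezing arguments work with pairs of elements which are unusually close together. On the real line such pairs are too few to say much about $A-A$. Our plan is to use all the absolute values of a number field, so that a typical pair has a chance to be close in one of them.

To see why this helps, suppose that $A$ consists of $n$ integers and that $q$ is a modulus for which about $n$ pairs $x\ne y$ satisfy $x\equiv y$. For these pairs, $q$ divides both $x-y$ and $f(x)-f(y)$, and these two numbers essentially determine the pair. If only a proportion $1/n$ of each difference set is divisible by $q$, then Theorem \ref{main} follows. Most of our work concerns sets for which no such moduli can be found. We will call them tight.

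The idea of writing the product formula as an identity for random partitions, and extracting equidistribution from it, comes from OpenAI's proof of the weak pinned distance theorem \cite{OAI}. The two lemmas of this section are versions of that idea. They are also relatives of Gallagher's larger sieve \cite{Ga}.

Let $K$ be a number field. For each place $v$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value. Give $v$ the mass $[K_v:\mathbb Q_v]/[K:\mathbb Q]$, so that the archimedean places have total mass $1$. The product formula and the height of $z\ne0$ are
\[
\int\log|z|_v\,dv=0,\qquad h(z)=\int\log^+|z|_v\,dv=h(1/z).
\]
A bounded number of field operations on numbers of height at most $h$ produces a number of height $O(1+h)$. The same is true of taking a root of a polynomial of bounded degree. See \cite[Chapter 1]{BG}.

A \emph{level} is a pair $(v,r)$ with $r>0$, and levels carry the measure $dv\,dr/r$. At each level we partition $K$ into \emph{cells}. If $v$ is non-archimedean, these are the closed balls of radius $r$. If $v$ is archimedean, we embed $K$ in $\mathbb C$ and use a square grid of side $r$, with uniformly random orientation and position. In this case cells have diameter at most $2r$, a ball of radius $r$ meets $O(1)$ cells, and a ball of radius $r/100$ lies in one cell with probability at least $1/2$. Let $\Omega$ be the measure space of triples $\omega=(v,r,\text{grid})$, and write $x\sim y$ if $x$ and $y$ share a cell of $\omega$. We also use $|\cdot|$ for the measure of a set.

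\begin{lemma}\label{overlap}
There is an absolute constant $c_0$ such that, for distinct $x,y\in K$,
\[
\int_\Omega(\one_{x\sim y}-\one_{r>1})\,d\omega=c_0,\qquad
\int_\Omega|\one_{x\sim y}-\one_{r>1}|\,d\omega\ll1+h(x-y).
\]
\end{lemma}

\begin{proof}
At a non-archimedean place, the integrals in $r$ are $-\log|x-y|_v$ and its absolute value. At an archimedean place, the probability that $x\sim y$ is a function of $t=|x-y|_v/r$ which is $1-O(t)$ and vanishes for $t>2$. The integrals are therefore $c_0-\log|x-y|_v$ and $O(1+|\log|x-y|_v|)$. Now integrate over $v$.
\end{proof}

For the rest of the paper, $\eps$ is small, $\beta=\eps/100$, the constant $\gamma>0$ is sufficiently small in terms of $\eps$, and $n$ is sufficiently large. Put
\[
\eta=n^{-\gamma^2},\qquad\theta=n^{-\gamma},\qquad\kappa=n^{-\eps/4},\qquad\sigma=\kappa^{\beta/4},\qquad J=n^{\eps/2}.
\]
The point of these choices is that $\theta$ is smaller than every power of $\eta$ which we meet, and $\sigma$ is smaller than every power of $\theta$ which we meet.

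Let $H\ge1$, and let $Q\subset K$ be a finite set whose elements have height at most $H$. Let $\mu$ be the uniform probability measure on $Q$. Masses and expectations refer to $\mu$. A cell $B$ is \emph{$t$-rare} if $\mu(B)\le t$. For $x\ne y$, let $R_t(x,y)$ be the measure of the set of $\omega$ at which $x$ and $y$ share a $t$-rare cell, and put $R_t(x,x)=0$. If $t\le1/2$ and the cell of $x$ is $t$-rare, then $x\not\sim y$ for at least half of the $y\in Q$. Lemma \ref{overlap} therefore gives
\begin{equation}\label{highrare}
|\{\omega:r>1\text{ and the cell of $x$ is $t$-rare}\}|\ll H,\qquad R_t(x,y)\ll H.
\end{equation}

\begin{definition}
The set $Q$ is \emph{tight} if $|Q|\ge n^\eps$ and $\E R_t(x,y)\le t^\beta H$ for both $t=\theta$ and $t=\kappa$. A point $x$ is \emph{good} if $\E_yR_\kappa(x,y)\le\sigma^2H$. A pair $(x,y)$ is \emph{good} if $x,y$ are distinct good points and $R_\kappa(x,y)\le\sigma^2H$.
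\end{definition}

By Markov's inequality, all but a proportion $O(\sigma^2)$ of the pairs in a tight set are good. The next lemma says that very few good points can be biased in the same direction.

\begin{lemma}\label{equi}
Let $Q$ be tight and write $g_y(\omega,B)=\one_B(y)-\mu(B)$.
\begin{enumerate}
\item Let $\varphi(\omega,B)$ be a real function supported on cells which are not $\kappa$-rare, with $\int\sum_B\varphi^2\,d\omega\ll1$. Then $|\int\sum_B\varphi g_y\,d\omega|\ll\sigma\sqrt H$ for all but $J$ good points $y$.
\item Let $S$ be a set of levels with $|S|\ll H$, and choose a ball of radius at most $r$ for each $(v,r)\in S$. Let $M(y)$ be the measure of the set of $\omega$, with level in $S$, at which the cell of $y$ meets the chosen ball. Then $M(y)=\E M+O(\sigma H)$ for all but $J$ good points $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Say that a cell is retained if it is not $\kappa$-rare or if its level is in $S$, taking $S=\emptyset$ in (1). Regard $g_y$ as a vector in the $L^2$ space of retained cells, and define
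\[
P(x,y)=\int(\one_{x,y\text{ share a retained cell}}-\one_{r>1})\,d\omega.
\]
Expanding the product shows that
\[
\langle g_x,g_y\rangle=P(x,y)-\E_{y'}P(x,y')-\E_{x'}P(x',y)+\E P.
\]
For $x\ne y$, Lemma \ref{overlap} gives $0\le c_0-P(x,y)\le R_\kappa(x,y)$. If the cell of $x$ is not $\kappa$-rare, then a proportion at least $\kappa/2$ of the points $y$ satisfy $y\ne x$ and $y\sim x$. Together with \eqref{highrare}, this shows that the integrand defining $P(x,x)$ has $L^1$ norm $O(H/\kappa)$. Hence
\begin{equation}\label{gram}
\|g_x\|^2\ll H/\kappa,\qquad\langle g_x,g_y\rangle\le O(\sigma^2H)\quad\text{for distinct good }x,y.
\end{equation}
The average of $g_y$ over any $J/2$ or more good points thus has norm $O(\sigma\sqrt H)$. Considering the two signs separately, we get $|\langle\varphi,g_y\rangle|\ll\sigma\sqrt H\|\varphi\|$ for all but $J$ good points. This proves (1). For (2), let $\varphi$ be the indicator function of the cells meeting the chosen balls, so that $\|\varphi\|^2\ll H$.
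\end{proof}

\section{Proof of Theorem \ref{second}}

We begin with the short deduction of Theorem \ref{second} from Theorem \ref{main}. Write $n=|A|$ and let $M$ be the maximum in the statement. Let $B$ be either $A$ or $f(A)$. Both difference sets have size at most $M$, so Theorem \ref{main} gives $|B-B|\gg n^{3-\eps}/M$.

The Pl\"unnecke--Ruzsa inequality \cite[Chapter 6]{TV} states that $|D+B|\le L|D|$ implies $|mB|\le L^m|D|$. With $D=B-B$, it gives
\[
|16B|\le M^{16}|B-B|^{-15}\ll M^{31}n^{-45+15\eps}.
\]
Comparing this with \eqref{KR}, we obtain $M\gg n^{\frac32+\frac1{5022}-\eps}$, which is enough. \qed

\section{Proof of Theorem \ref{main}}

We will prove the bound with $2\eps$ in place of $\eps$. After affine changes of variable, we may assume that $f=X^k+c_{k-2}X^{k-2}+\dots+c_1X$. After passing to a subset, we may assume that $f$ is injective on $A$. Write $n=|A|$.

We may also assume that $A\subset\Qb$ and that the coefficients of $f$ are algebraic of height $O(1)$. Indeed, let $\mathcal R_0$ be the $\mathbb Q$-algebra generated by the coefficients and critical points of $f$. Obtain $\mathcal R$ by adjoining $A$ and inverting all nonzero differences within $A$, within $f(A)$, between critical points and between critical values. There is a nonzero $b\in\mathcal R_0$ such that every homomorphism $\mathcal R_0\to\Qb$ which does not kill $b$ extends to $\mathcal R$ \cite[Proposition 5.23]{AM}. By Noether normalization, $\mathcal R_0$ is integral over a polynomial ring. Sending its variables to suitable roots of unity gives such a homomorphism, under which the coefficients of $f$ have heights bounded independently of $A$. Applying it preserves our hypotheses and does not enlarge either difference set.

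The next task is to find the right unit $H$ for measuring heights.

\begin{definition}
For $h\ge1$, a set $Y\subset\Qb$ is an \emph{$h$-line} if $(y''-y)/(y'-y)$ has height at most $h$ for all $y,y',y''\in Y$ with $y\ne y'$.
\end{definition}

\begin{lemma}\label{normal}
Let $h\ge1$ be minimal such that $A$ contains an $h$-line of size at least $n^{1-\eps}$. Then either $|A-A||f(A)-f(A)|\gg n^{3-2\eps}$, or at least half of the elements of $A$ have height $O(h)$, after a dilation of $A$ if $f=X^k$.
\end{lemma}

\begin{proof}
Write the line as $Y=a+bW$ with $0,1\in W$, so that the elements of $W$ have height at most $h$. Put $F(X)=b^{-k}f(a+bX)$. Each coincidence $F(w_1)-F(w_2)=F(w_3)-F(w_4)$ in $W$ is a linear equation of height $O(h)$ in the non-constant coefficients of $F$.

Suppose that these equations have a second, independent solution $G$. Then the map $(w,w')\mapsto(F(w)-F(w'),G(w)-G(w'))$ has a nonzero Jacobian, which vanishes at only $O(|W|)$ points of $W^2$. By B\'ezout's theorem the map is $O(1)$-to-one on the other points. Its first coordinate determines its second on $W^2$, so $|f(A)-f(A)|\gg|Y|^2$ and the first alternative holds.

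Otherwise, Cramer's rule shows that the non-constant coefficients of $F$ have height $O(h)$. One of them is $ka/b$. Considering $F(X-a/b)$, we see that each $c_jb^{j-k}$ has height $O(h)$. If some $c_j\ne0$ then $h(b)\ll h$, and if not, we dilate so that $b=1$. Either way, the elements of $Y$ have height $O(h)$.

Let $Z$ be the set of elements of $A$ of height greater than $Ch$, with $C$ large. Take maximal sets $Z_1,Z_2\subset Z$ for which the translates $z-Y$ with $z\in Z_1$ are disjoint, and the translates $f(z)-f(Y)$ with $z\in Z_2$ are disjoint. To each $z\in Z$ assign $(z_1,z_2)\in Z_1\times Z_2$ with $z-z_1\in Y-Y$ and $f(z)-f(z_2)\in f(Y)-f(Y)$. If $z\ne z'$ received the same pair, then $t=z-z'$ and $f(z)-f(z-t)$ would have height $O(h)$. Then so would $z$, contradicting the choice of $C$. Therefore
\[
|Z|\le|Z_1||Z_2|\le|A-A||f(A)-f(A)|/|Y|^2,
\]
and the first alternative holds if $|Z|\ge n/2$.
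\end{proof}

The following is a version of Beck's theorem for these lines.

\begin{lemma}\label{beck}
Suppose that some $h$-lines $Y\subset A$, each of size at least $n^\eps/3$, carry weights $w(Y)\ge0$. Suppose that $\sum w(Y)|Y|^2\ge n^{2-3\beta}$, and that the lines through any two distinct points have total weight $O(1)$. Then $A$ contains an $O(h)$-line of size at least $n^{1-\eps}$.
\end{lemma}

\begin{proof}
Give each incidence $x\in Y$ the weight $w(Y)|Y|$. Repeatedly delete points whose remaining incidences weigh less than $n^{1-4\beta}$, and lines which have lost more than half of their points. This removes weight at most $2n^{2-4\beta}$, so some points survive. We work only with the survivors. Each has $\gg n^{1-4\beta}$ neighbors, meaning points which share a line with it.

Say that a set is \emph{spanned} if its elements are linear combinations of $O(1)$ fixed generators, with coefficients of height $O(h)$. Given a spanned set $X$, let $Z$ be the set of points with at least $cn^{-4\beta}|X|$ neighbors in $X$, where $c$ is small. There are $\gg n^{1-4\beta}|X|$ neighboring pairs in $X\times Z$, and so $|Z|\gg n^{1-4\beta}$. Join each $z\in Z$ to each of its neighbors in $X$ by a line. There are two possibilities.

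If for some $z$ these lines are disjoint apart from $z$, then their union has size at least $n^{\eps/2}|X|$. It is spanned once $z$ is added to the generators, and we replace $X$ by it. Otherwise, each $z\in Z$ has neighbors $x\ne x'$ in $X$ whose lines meet at a second point. Then $(x-z)/(x'-z)$ has height at most $2h$, and hence $Z$ is spanned. In this case we stop if $|X|\ge n^{1-5\beta}$, and otherwise replace $X$ by $Z$. Starting from one point, the process stops after $O(1/\eps)$ steps, because the first possibility cannot occur when $|X|\ge n^{1-5\beta}$. We obtain a spanned set containing $\gg n^{2-9\beta}$ neighboring pairs, and we may add the lines joining these pairs to it.

Suppose that the coefficients have height at most $Ch$. If the generators satisfy a nontrivial linear relation with coefficients of height at most $10(C+1)h$, eliminate one of them and increase $C$. After $O(1)$ eliminations there is no such relation. The map taking a point to its coefficient vector then sends $h$-lines into complex lines. Project these vectors generically to $\mathbb C^2$.

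The complex Szemer\'edi--Trotter theorem \cite{To,Za} states that $n$ points of $\mathbb C^2$ determine $O(n^2/m^3+n/m)$ lines with at least $m\ge2$ points. So the lines with between $n^\eps/6$ and $m$ points cover $O(n^{2-\eps}+nm)$ pairs, and some line has $\gg n^{1-9\beta}$ points. The ratios on this line can be read off from one coefficient, so they have height $O(h)$.
\end{proof}

By Lemma \ref{normal}, we may discard at most half of $A$ and fix $H\ge1$ such that
\begin{equation}\label{standing}
h(a)\le H\text{ for all }a\in A,\quad\text{and every $h$-line in $A$ of size at least $n^{1-\eps}$ has }h\gg H.
\end{equation}
Let $K$ be a number field containing $A$, the coefficients and critical points of $f$, and the roots of $f(X)-f(a)$ and $f(X)-f(X-d)$ for all $a\in A$ and all nonzero $d\in A-A$. Put
\[
\chi(v)=\one_{v\text{ archimedean}}+\sum_c|\log|c|_v|,
\]
where $c$ runs over $k!$, the nonzero coefficients of $f$, and the nonzero differences between critical points and between critical values. Then $\int\chi\,dv\ll1$. When working at a place $v$, we drop it from the absolute value. We write $a\preceq b$ or $a=O_v(b)$ if $|a|\le e^{O(\chi(v))}b$, and $a\asymp b$ if $a\preceq b\preceq a$.

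Call a set $Q$ \emph{flat} if $\sqrt\eta H\ge1$ and $Q$ contains a $\sqrt\eta H$-line of size at least $|Q|/3$. For a pair $p=(x,y)$, write $d(p)=x-y$ and $\delta(p)=f(x)-f(y)$. If $x\ne y$, these two numbers determine $p$ up to $k-1$ choices. The next result is the heart of the matter, and we prove it in Section \ref{sec:tight}.

\begin{proposition}\label{count}
Consider a family of disjoint tight subsets of $A$, none of them flat. Let $P$ be the number of ordered pairs of distinct points lying in the same member of the family. Let $D$ and $E$ be the sets of values of $d$ and $\delta$ on these pairs. Then
\begin{equation}\label{goal}
P^2\ll n^{1+\eps}|D||E|.
\end{equation}
\end{proposition}

Note that \eqref{goal} also holds for a family of disjoint sets of size less than $n^\eps$, since then $P\le n^{1+\eps}$ and $P\le k|D||E|$.

\begin{proof}[Proof of Theorem \ref{main}]
Say that $\omega$ \emph{divides} $z\ne0$ if $r\le1$ and $|z|_v\le e^{C\chi(v)}\sqrt r$, where $C$ is a large constant. The divisors of a number of height $O(H)$ have measure $O(H)$. Say that a cell is \emph{usable} if $r\le1$ and all of its points satisfy $|x|_v\le3r^{-1/(2k)}$. If $x\ne y$ share a usable cell of $\omega$, then $\omega$ divides both $x-y$ and $f(x)-f(y)$.

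Call $Q\subset A$ \emph{terminal} if it is tight or has size less than $n^\eps$. If $Q$ is not terminal, fix $t\in\{\theta,\kappa\}$ with $\E R_t>t^\beta H$. The \emph{children} of $Q$ at $\omega$ are its intersections with the usable $t$-rare cells of $\omega$. A $t$-rare cell $B$ contributes at most $t\mu(B)$ to the integrand of $\E R_t$. Every point of an unusable cell with $r\le1$ satisfies $|x|_v>r^{-1/(2k)}$. By this and \eqref{highrare}, the unusable cells contribute $O(tH)$ in total. Hence
\begin{equation}\label{children}
\frac1H\int\sum_{\text{children }Q'}|Q'|(|Q'|-1)\,d\omega\ge\tfrac12t^\beta|Q|^2.
\end{equation}

For $M=(\omega_1,\dots,\omega_j)$ with $j\ge0$, let $\mathcal Q(M)$ be the family of terminal sets reached from $A$ by passing to a child at $\omega_1$, then at $\omega_2$, and so on. These sets are disjoint, and there are none unless $j\le1/\gamma$. Give the sequences of each length $j\le1/\gamma$ the measure $dM=H^{-j}d\omega_1\cdots d\omega_j$. We have
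\begin{equation}\label{total}
\int\sum_{Q\in\mathcal Q(M)}|Q|(|Q|-1)\,dM\gg n^{2-2\beta}.
\end{equation}
Indeed, the same integral started from any $Q$ is at least $|Q|^{1-2\beta}(|Q|-1)$. This is trivial for terminal sets. It follows for other sets by induction from \eqref{children}, since children have size at most $t|Q|$ and $t^{-\beta}\ge2$.

If $x\ne y$ lie in the same member of $\mathcal Q(M)$, then every entry of $M$ divides $x-y$. So each pair contributes $O(1)$ to \eqref{total}. If flat tight sets accounted for half of \eqref{total}, Lemma \ref{beck} would give an $O(\sqrt\eta H)$-line of size at least $n^{1-\eps}$, contradicting \eqref{standing}. We may therefore discard them.

Let $D_M$ and $E_M$ consist of the nonzero elements of $A-A$ and $f(A)-f(A)$ which are divisible by every entry of $M$. Then $\int|D_M|\,dM\ll|A-A|$, and similarly for $E_M$. By \eqref{goal} and the Cauchy--Schwarz inequality,
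\[
n^{2-2\beta}\ll n^{\frac{1+\eps}2}\int(|D_M||E_M|)^{1/2}dM\ll n^{\frac{1+\eps}2}\big(|A-A||f(A)-f(A)|\big)^{1/2}.
\]
Rearranging completes the proof.
\end{proof}

\section{Proof of Proposition \ref{count}}\label{sec:tight}

\subsection{Two Lemmas on Graphs}

Let $G$ be a bipartite multigraph with at most $n^2$ edges, with vertex classes $D$ and $\W$ and average degrees $m_D$ and $m_\W$. We identify $G$ with its edge set. Say that $G$ is \emph{balanced} if no degree exceeds $n^\beta$ times the average in its class.

\begin{lemma}\label{piece}
Let $G$ be balanced. Any set of at least $|G|/10$ edges contains a subgraph $G'$, with classes $D',\W'$ and average degrees $\gg n^{-3\beta}m_D$ and $\gg n^{-3\beta}m_\W$, such that
\begin{equation}\label{expand}
\frac{e(X,Y)}{|G'|}\le\left(\frac{|X|}{|D'|}\cdot\frac{|Y|}{|\W'|}\right)^{1/(2-\beta)}\qquad(X\subset D',\ Y\subset\W').
\end{equation}
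Moreover, suppose that each vertex of $G'$ is given a set of measure at most $M$ in some measure space. Let $S^*$ be the set of points lying in $S_W$ for at least $\lambda|\W'|$ vertices $W$. Then the average of $|(S_d\cap S_W)\setminus S^*|$ over the edges $(d,W)$ of $G'$ is at most $\lambda^{\beta/4}M$.
\end{lemma}

\begin{proof}
Choose $G'$ to maximize $|G'|^{2-\beta}/(|D'||\W'|)$. This gives \eqref{expand}. It also shows that the product of the two average degrees is $\gg n^{-2\beta}m_Dm_\W$, and the separate bounds follow because $G$ is balanced. Suppose that a point outside $S^*$ lies in proportions $a$ and $b$ of the sets $S_d$ and $S_W$. By \eqref{expand}, it lies in $S_d\cap S_W$ for a proportion at most $\lambda^{\beta/4}\sqrt{ab}$ of the edges. Integrate and apply the Cauchy--Schwarz inequality.
\end{proof}

The next proof uses the principle, due to Arora, Barak and Steurer \cite{ABS}, that a graph in which small sets expand has few large eigenvalues.

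\begin{lemma}\label{lists}
Let $G$ be balanced, and attach vectors $u_d$ and $c_W$ of norm $O(1)$ in a real Hilbert space to its vertices. Suppose that, for each $W$ and each unit vector $w$, all but $n^{-\eps/3}m_\W$ of the edges $(d,W)$ satisfy $\langle w,u_d-c_W\rangle=O(\sigma)$. Then there are lists $\mathcal L(d)$ of at most $n^{5\beta}$ vectors such that $c_W$ is within $O(\theta^9)$ of $\mathcal L(d)$ for at least $4/5$ of the edges.
\end{lemma}

\begin{proof}
Take $G'$ from Lemma \ref{piece}, and give its classes their uniform probability measures $\pi$. Ignore edges at vertices whose degree exceeds $100$ times the average. By \eqref{expand}, at least $4/5$ of the edges remain. Define $T:L^2(D')\to L^2(\W')$ by
\[
\langle T\varphi,\psi\rangle=\frac1{|G'|}\sum_{\text{remaining }(d,W)}\varphi(d)\psi(W).
\]
Both $T$ and $T^*$ have norm at most $100$ on $L^1$. Put $\alpha=\beta/(2-\beta)$. For $\varphi\ge0$, the bound $\pi(\varphi>s)\le\min\{\|\varphi\|_1/s,\|\varphi\|_2^2/s^2\}$ gives
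\[
\int_0^\infty\pi(\varphi>s)^{1/(2-\beta)}ds\ll\|\varphi\|_1^\alpha\|\varphi\|_2^{1-\alpha}\le\|\varphi\|_2.
\]
Applying \eqref{expand} to level sets, we get $\|T\varphi\|_2\ll\|\varphi\|_1^\alpha\|\varphi\|_2^{1-\alpha}$, and likewise for $T^*$.

Apply $T$ and $T^*$ alternately, $t$ times in all, to a point mass of $L^1$ norm $1$. The result has $L^2$ norm $O_t(n^{(1-\alpha)^t})$. The average of its squared norm over the starting point is the sum of the $2t$-th powers of the singular values of $T$. So $T$ has $O_t(\theta^{-18t}n^{2(1-\alpha)^t})$ singular values exceeding $\theta^9$. This is at most $1/\sigma$ if $t$ is large in terms of $\eps$ and $\gamma$ is small enough.

Now apply $T$ to the vector-valued function $u$. There is a subspace $V$ of dimension at most $1/\sigma$ from which $Tu(W)$ has mean square distance $O(\theta^{18})$. The exceptional edges in the hypothesis number at most $\sigma^2$ times the average degree of $\W'$. Testing against unit vectors gives
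\[
Tu(W)=a_Wc_W+O(\sigma),
\]
where $a_W$ is the remaining degree of $W$ divided by the average. Discard the vertices with $a_W<1/10$ and apply Markov's inequality. We find that $c_W$ is within $O(\theta^9)$ of $V$ for at least $3/5$ of the edges of $G'$. Let $\Pi$ be the projection onto $V$. Applying the hypothesis to an orthonormal basis of $V$ gives $\|\Pi(u_d-c_W)\|\ll\sqrt\sigma$ for all but $\sigma|G'|$ edges. Thus $\|c_W-\Pi u_d\|\ll\theta^9$ for at least half of the edges of $G'$.

Add $\Pi u_d$ to $\mathcal L(d)$ for each $d\in D'$, remove these edges, and repeat until fewer than $|G|/10$ edges are left. Each round removes $\gg n^{-3\beta}m_D$ edges per new list entry, so the lists have total size $O(n^{3\beta}|D|)$. The vertices with lists longer than $n^{5\beta}$ meet $O(n^{-\beta}|G|)$ edges, and we empty their lists.
\end{proof}

\subsection{Three Kinds of Tight Set}

At a place $v$, define
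\[
N(z,\rho)=\max_{1\le i\le k}|f^{(i)}(z)/i!|\,\rho^i.
\]
Multiplying $\rho$ by $\lambda\ge1$ multiplies $N$ by a factor between $\lambda$ and $\lambda^k$. By Taylor expansion,
\begin{equation}\label{N1}
|f(x)-f(y)|\preceq N(z,\rho)\frac{|x-y|}\rho\quad\text{and}\quad N(x,\rho)\asymp N(z,\rho)\qquad\text{if }|x-z|,|y-z|\preceq\rho.
\end{equation}
Also, if $z$ is a root of $f-w$ nearest to $x$, then
\begin{equation}\label{N2}
|f(x)-w|\asymp N(z,|x-z|).
\end{equation}
Indeed, both sides are $\asymp\prod_i\max\{|x-z|,|z-z_i|\}$, where the $z_i$ are the roots of $f-w$.

Let $Q\subset A$ be tight, and give $f(Q)$ its uniform measure. Among closed balls centered in $f(Q)$, let $r_0(v)$ be the least radius of one with mass greater than $\theta$. Let $r_1(v)$ be the least radius of one with mass at least $1-\theta$, and let $w(v)$ be its center. Thus sets of diameter less than $r_0$ have mass at most $\theta$, and sets of diameter less than $r_1$ have mass less than $1-\theta$. Put
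\[
\Phi=\log(r_1/r_0),\qquad\Lambda=\chi+|\log r_0|+|\log r_1|+\log^+|w|.
\]
Most pairs have $|\delta|\preceq r_1$. If $m$ is the median of $|f(x)|$, then $r_0\preceq m$ and $|w|\preceq\max\{m,r_1\}$. At an archimedean place, covering the larger ball by small ones gives $r_1/r_0\gg\theta^{-1/2}$. It follows that
\begin{equation}\label{Lambda}
\int\Lambda\,dv\ll H+\int\Phi\,dv,\qquad\int\Phi\,dv\gg\log(1/\theta).
\end{equation}
We say that $Q$ is of the \emph{first kind} if $\int\Phi\,dv\ge\theta H$.

Suppose that it is not. Then $H\ge1/\theta$ and $\int\Lambda\,dv\ll H$. Call $x$ an \emph{inlier} at $v$ if $|f(x)-w|\le r_1$, and an \emph{outlier} otherwise. For each root $z$ of $f-w$, define $\rho_z$ by $N(z,\rho_z)=r_1$. Assign each inlier to a nearest root. The inliers assigned to $z$ form the \emph{branch} of $z$, whose mass we call $m_z$. By \eqref{N2}, they satisfy $|x-z|\preceq\rho_z$. We have $|\log\rho_z|\ll\Lambda$, and all roots and inliers have absolute value at most $R=e^{C\Lambda}$ for a suitable constant $C$. Put $T(z,z')=\log^+(|z-z'|/\rho_z)$.

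We say that $Q$ is of the \emph{second kind} or the \emph{third kind} if, respectively,
\begin{equation}\label{kinds}
\int\E\log^+\frac{|y|}R\,dv\gg\eta H\qquad\text{or}\qquad\int\max_{z,z'}m_zm_{z'}T(z,z')\,dv\gg\eta H.
\end{equation}

\begin{lemma}
A tight set which is not flat is of one of the three kinds.
\end{lemma}

\begin{proof}
Suppose that $Q$ is not of the first kind. Put $\rho(x)=\rho_z$ if $x$ is in the branch of $z$, and $\rho(x)=\min_z\rho_z$ if $x$ is an outlier. Expectations in this proof are over $x\ne y$. We must have
\begin{equation}\label{notflat}
\E\int\left|\log\frac{|x-y|}{\rho(x)}\right|dv\ge\eta H.
\end{equation}
Otherwise, for some $x$, the integral is at most $2\eta H$ for half of the points $y\ne x$. The ratios $(y-x)/(y'-x)$ for these points have height $O(\eta H)$, which makes $Q$ flat.

For a large constant $C$, a set containing $x$ with diameter less than $\rho(x)e^{-\Phi-C\chi}$ has mass at most $\theta$. Indeed, either it contains no inlier, or its image has diameter less than $r_0$ by \eqref{N1}. Consequently
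\[
\E\int\log^+\frac{\rho(x)}{|x-y|}\,dv\le\int(\Phi+O(\chi))\,dv+O(\E R_\theta)\ll\theta^\beta H.
\]
So most of \eqref{notflat} comes from $\log^+(|x-y|/\rho(x))$. If $x$ and $y$ lie in the branches of $z$ and $z'$, this is at most $T(z,z')+O(\chi)$, because \eqref{N1} gives $\rho_{z'}\preceq\max\{\rho_z,|z-z'|\}$. The other pairs have probability $O(\theta)$, and for them it is at most $O(\Lambda)+\log^+(|x|/R)+\log^+(|y|/R)$. One of the bounds \eqref{kinds} follows.
\end{proof}

Split the family in Proposition \ref{count} into $O(\log n)$ subfamilies, in each of which the sets are of one kind and have sizes within a factor of two. It suffices to prove $P^2\ll n^{1+3\eps/4}|D||E|$ for each subfamily. We will do so by finding a nonempty set $G_1$ of pairs, with set of differences $D_1$ and set of first coordinates $X_1$, and a rule for when a pair \emph{passes} a value $\delta\in E$, such that the following hold.
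\begin{enumerate}
\item[(i)] $|G_1|^2/(|D_1||X_1|)\ge n^{-7\beta}P^2/(n|D|)$.
\item[(ii)] For each $d\in D_1$, a proportion at least $n^{-16\beta}$ of the $(p,p')\in G_1^2$ with $d(p)=d(p')=d$ are such that $p'$ passes $\delta(p)$.
\item[(iii)] For each $\delta$ and $x$, at most $J$ pairs $(x,y)\in G_1$ pass $\delta$.
\end{enumerate}
This is enough. Since $p'$ and $\delta(p)$ determine $p$ up to $k-1$ choices, (ii) and (iii) give
\[
n^{-16\beta}|G_1|^2/|D_1|\le kJ|E||X_1|,
\]
and (i) then gives the required bound.

We make one further remark. Given $\gg\theta^7P$ pairs, dyadic pigeonholing selects at least $\theta^8P$ of them whose differences have multiplicities within a factor of two. Call such a set \emph{regular}. Joining $d(p)$ to the first point of $p$, to its second point, or to the tight set containing it makes a regular set into a balanced graph in three ways.

\subsection{The First Kind}

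We work in the $L^2$ space of levels. For $d=x-y\ne0$, let $u_d(v,r)$ be the average of $\one_{x\sim y}-\one_{r>1}$ over grids. This depends only on $d$. For $x,y\in Q$, define $u_{x,y}$ in the same way, but counting only cells which are not $\kappa$-rare. For a good pair, $\|u_{x,y}-u_{x-y}\|\le\sigma\sqrt H$. Put
\[
c_x=\E_yu_{x,y},\qquad c_Q=\E_xc_x,\qquad\xi_{x,y}=u_{x,y}-c_x-c_y+c_Q.
\]
For $x\ne y$, all these vectors have norm $O(\sqrt H)$. Summing over cells which are not $\kappa$-rare, and averaging over grids, we have
\begin{equation}\label{linear}
u_{x,y}-c_x=\sum_B\one_B(x)g_y,\qquad c_x-c_Q=\sum_B\mu(B)g_x,\qquad\xi_{x,y}=\sum_Bg_xg_y.
\end{equation}
Finally, define
\[
V_\delta(v,r)=\int\mathcal K(\log r,\log r')\,u_\delta(v,r')\frac{dr'}{r'},\qquad\mathcal K(s,t)=\frac{|s|}{(|s|+|t|)^2}.
\]
Since $\mathcal K(s,t)\le1/(|s|+|t|)$, Hilbert's inequality gives $\|V_\delta\|\ll\sqrt H$.

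\begin{claim}
The average of $\langle\xi_p,V_{\delta(p)}\rangle$ over pairs $p$ of distinct points of $Q$ is $\gg\theta^7H$.
\end{claim}

Assume this for the moment. Each inner product is $O(H)$, so there is a regular set $G$ of good pairs with $\langle\xi_p,V_{\delta(p)}\rangle\gg\theta^7H$. Divide all vectors by $\sqrt H$. By \eqref{linear} and Lemma \ref{equi}(1), Lemma \ref{lists} applies to the three graphs on $G$, with the vectors $c_x$, $c_y$ and $c_Q$ respectively. Let $G_1$ be the set of pairs for which all three conclusions hold. Then $|G_1|\ge2|G|/5$, which gives (i).

The pairs in $G_1$ with a given difference fall into at most $n^{15\beta}$ classes, according to their three list entries. Two pairs in one class have $\|\xi_p-\xi_{p'}\|\ll\theta^9\sqrt H$. So (ii) holds if we say that $p'$ passes $\delta$ when $\langle\xi_{p'},V_\delta\rangle\ge\theta^8H$. Property (iii) follows from \eqref{linear} and Lemma \ref{equi}(1).

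\begin{proof}[Proof of Claim]
Take partitions $\omega,\omega'$ at the same place, with radii $r,r'$ and independent grids. Since $\E_xg_x=0$,
\begin{equation}\label{psd}
\E_{x,y}\Big[\sum_Bg_xg_y\cdot(\one_{f(x)\sim'f(y)}-\one_{r'>1})\Big]=\sum_{B,B'}\operatorname{Cov}(\one_B,\one_{B'}\circ f)^2,
\end{equation}
where $B'$ runs over the cells of $\omega'$. We integrate this against $\mathcal K$. As $\int\mathcal K(s,t)\,dt=2$, the terms with $x=y$ contribute $O(H/(\kappa|Q|))$ by \eqref{gram}, which is negligible. The other terms give the quantity in the claim, up to the factor $1-1/|Q|$.

Consider a place with $\Phi>C\chi$, where $C$ is large. Let $w_0$ be the center of the ball defining $r_0$. By \eqref{N2}, some root $z$ of $f-w_0$ has a set of mass at least $\theta/k$ within distance $O_v(\rho)$ of it, where $N(z,\rho)=r_0$. Suppose that
\[
e^{\Phi/(8k)}\le r/\rho\le e^{\Phi/(4k)},\qquad e^{\Phi/2}\le r'/r_0\le e^{3\Phi/4}.
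\]
With probability at least $1/4$, one cell $B$ contains this set and one cell $B'$ contains $f(B)$. The diameter of $B'$ is less than $r_1$, so the corresponding covariance is at least $\theta^2/k$.

The balls defining $r_0$ and $r_1$ intersect, and so $|\log r|,|\log r'|\ll\Lambda$ in this range. Hence the place contributes $\gg\theta^4\Phi^3/\Lambda^2$. By \eqref{Lambda}, such places account for at least half of $F=\int\Phi\,dv$, and $\int\Lambda\,dv\ll F/\theta$. By H\"older's inequality, the total is $\gg\theta^6F\ge\theta^7H$.
\end{proof}

\subsection{The Second Kind}

For a pair $p=(x,y)$ and a large constant $C$, let
\[
Z(p)=\{(v,r):\max\{R,e^{C\chi}|x|\}<r<e^{-C\chi}|y|\}.
\]
At these levels, $1<r\le\min\{|d(p)|,|\delta(p)|\}$. The event $|y|>R$ has probability at most $\theta$, so \eqref{kinds} gives $\E|Z(p)|\ge c\eta H-O(\theta H)$. Let $G_1$ be the set of good pairs with $|Z(p)|\ge c\eta H/4$. Since always $|Z(p)|\ll H$, there are $\gg\eta P$ of them, which gives (i).

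For a fixed difference $d$, the sets $Z(p)$ lie in a common set of measure $O(H)$. By the Cauchy--Schwarz inequality, a proportion $\gg\eta^2$ of the $(p,p')$ have $|Z(p)\cap Z(p')|\gg\eta^2H$. So (ii) holds if we say that $p'$ passes $\delta$ when
\[
|\{(v,r)\in Z(p'):r\le|\delta|_v\}|\ge\sqrt\theta H.
\]
For (iii), apply Lemma \ref{equi}(2) to the levels with $R<r\le|\delta|_v$ and the balls of radius $r$ about $0$. Only outliers can lie in cells which miss these balls. Hence, for all but $J$ good points $y$, this happens on a set of measure $O(\theta H)$. But it happens at every level of $Z(x,y)$.

\subsection{The Third Kind}

Here $f$ folds distant branches onto one ball. A difference between two branches reveals the approximate value of $f'$, and this allows us to predict $\delta$ from $d$ within a branch.

At each place choose $z,z'$ attaining the maximum in \eqref{kinds}. Put $\Delta=|z-z'|$ and $\tau=T(z,z')/(12k^2)$. We have $\int\tau\,dv\ll H$ and $\int(\Phi+\chi)\,dv\ll\theta H$. We may therefore keep only the places with
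\[
m_zm_{z'}\gg\eta,\qquad\tau>C(\Phi+\chi),
\]
where $C$ is large, and still have $\int m_zm_{z'}\tau\,dv\gg\eta H$. Since $N(z',\Delta)\asymp N(z,\Delta)\ge e^{T(z,z')}r_1$, both branches lie within $\Delta e^{-10k\tau}$ of their roots.

One of $z,z'$ is at distance at least $\Delta e^{-\tau}$ from every critical point. Otherwise they are that close to critical points $c,c'$ with $|c-c'|\asymp\Delta$. Then $c\ne c'$, so $\Delta\asymp1$, and $f(z)=f(z')$ gives $|f(c)-f(c')|\preceq e^{-\tau}$. This is impossible, because $f$ is critically injective. Relabel so that $z$ is the root in question. Factorizing $f'$ shows that, if $s\ge\tau$ and $|a-z|,|b-z|\preceq\Delta e^{-5s}$, then
\begin{equation}\label{slope}
f'(a)=f'(z)(1+O_v(e^{-4s})),\qquad f(a)-f(b)=f'(z)(a-b)(1+O_v(e^{-4s})).
\end{equation}

Let $S_x$ be the set of $(v,s)$ such that $v$ has been kept, $x$ is in the branch of $z$, and $\tau\le s\le2\tau$. We use the measure $dv\,ds$. Always $|S_x|\ll H$, and $|S_x|\gg\eta H$ for a proportion $\gg\eta$ of the points. Take a regular set of good pairs $(x,y)$ whose first points have this property. Apply Lemma \ref{piece} to the graph joining $x-y$ to $x$, and call the result $G'$.

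For $(v,s)\in S_x$, put $r=\Delta e^{-5ks}$. Say that $y$ is \emph{near} if $|y-z|\le e^{2\chi}r$, and \emph{opposite} if $|y-z'|\le e^{2\chi}r$. Lemma \ref{equi}(2), applied to the balls of radius $r$ about $z$ and $z'$, gives the following.
\begin{itemize}
\item[$(*)$] For any $S\subset S_x$, all but $J$ good points $y$ are near on a subset of $S$ of measure at least $c\eta|S|-O(\sigma H)$. The same holds for being opposite.
\end{itemize}
In each application of $(*)$, the exceptions form a proportion $O(\sigma)$ of the edges of $G'$. We use the last part of Lemma \ref{piece} twice, to confine first the places and then the values of $f'(z)$ to sets which do not depend on $x$.

First, let $S_d=\{(v,s):0<s\le|\log|d|_v|\}$, which has measure $O(H)$. Take $(v,s)\in S_x$. If $|\log\Delta|\ge2s$, then $(v,s)\in S_{x-y}$ for every opposite $y$. If $|\log\Delta|<2s$, then the same holds for every near $y\ne x$. Let $S^*$ be the set given by Lemma \ref{piece} with $\lambda_1=\eta^{12/\beta}$, so that $|S^*|\ll H/\lambda_1$. Applying $(*)$ to the two corresponding parts of $S_x\setminus S^*$, we find that the average of $|S_x\setminus S^*|$ over $G'$ is $O(\eta^2H)$.

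Second, for each $(v,s)\in S^*$, partition $K\setminus\{0\}$ into classes within which $|a/b-1|\le e^{-2s}$. We can do this so that every set $\{b:|b/a-1|\le e^{-2s}\}$ meets $O(1)$ classes, using cosets at non-archimedean places and boxes in logarithmic coordinates otherwise. An \emph{address} is a triple $(v,s,\text{class})$, with counting measure on the classes. The addresses of $x$ are those for which $(v,s)\in S_x\cap S^*$ and the class contains $f'(z)$. The addresses of $d$ are those whose class meets $\{b:|b/f'(a)-1|\le e^{-2s}\}$ for some root $a$ of $f(X)-f(X-d)$ with $f'(a)\ne0$. These have measure $O(H/\lambda_1)$.

If $y$ is opposite at an address of $x$, then this is also an address of $d=x-y$. To see this, consider
\[
q(X)=f(z+dX)-f(z+dX-d).
\]
The difference operator is invertible modulo constants over $\mathbb Z[1/k!]$, so the largest coefficient of $q$ has size $\asymp N(z,\Delta)$. On the other hand, \eqref{N1} gives
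\[
|q(0)|=|f(z')-f(z-d)|\preceq e^{-5ks}N(z,\Delta).
\]
Hence $q$ has a root of size $O_v(e^{-5s})$. This gives a root $a$ of $f(X)-f(X-d)$ with $|a-z|\preceq\Delta e^{-5s}$, and \eqref{slope} applies.

Now use Lemma \ref{piece} and $(*)$ again, with $\lambda_2=(\eta^3\lambda_1)^{4/\beta}$. We obtain a set $S^{**}$ of measure $O(H/\lambda_2)$ such that the addresses of $x$ outside $S^{**}$ have average measure $O(\eta^2H)$. For $p=(x,y)$, let $Z(p)$ be the set of addresses of $x$ in $S^{**}$ at which $y$ is near. By Markov's inequality and $(*)$, at least half of the edges of $G'$ have $|Z(p)|\gg\eta^2H$. Let $G_1$ be the set of these edges. Property (i) follows from the degree bounds in Lemma \ref{piece}.

Say that $(x,y)$ passes $\delta$ if the set of $(v,s)\in S_x$ at which
\begin{equation}\label{test}
y\text{ is near}\qquad\text{and}\qquad|f'(z)(x-y)/\delta-1|\le e^{-s}
\end{equation}
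has measure at least $\sqrt\theta H$. Fix a difference $d$. By the Cauchy--Schwarz inequality, a proportion $\gg\eta^4\lambda_2$ of the $(p,p')$ with this difference have $|Z(p)\cap Z(p')|\gg\eta^4\lambda_2H$. At a common address, the values of $f'(z)$ for the two pairs lie in one class. So \eqref{slope} shows that $p'$ satisfies \eqref{test} with $\delta=\delta(p)$. Since $\eta^4\lambda_2\ge\theta^{1/4}$, this proves (ii).

For (iii), fix $\delta$ and $x$, and consider those $(v,s)\in S_x$ for which \eqref{test} has a solution $y$. Put $d_0=\delta/f'(z)$. The solutions lie in the ball about $x-d_0$ of radius $r'=|d_0|e^{-s}$. By \eqref{slope}, any $y$ whose cell at level $(v,r')$ meets this ball satisfies
\[
f(x)-f(y)=\delta(1+O_v(e^{-s})).
\]
If $|\delta|\le r_1e^{\tau/2}$, these values $f(y)$ form a set of diameter less than $r_0$. If $|\delta|>r_1e^{\tau/2}$, these points $y$ are outliers, since $x$ is an inlier. In both cases they have mass at most $\theta$. The map $(v,s)\mapsto(v,r')$ preserves measure. By Lemma \ref{equi}(2), all but $J$ good points therefore satisfy \eqref{test} only on a set of measure $O(\theta H)$.

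This proves (iii), and completes the proofs of Proposition \ref{count} and Theorem \ref{main}. \qed

\section{Conclusions and Future Directions}

Critical injectivity was used only once, to show that one of two folded branches stays away from the critical points. The simplest polynomial which escapes the argument is $(X^2-1)^2$. We expect Theorem \ref{main} to hold for every nonlinear polynomial, but we have not proved this.

The method depends on the fact that $x-y$ divides $f(x)-f(y)$. It therefore gives no comparable bound for $|A+A||A^2+A^2|$, and it does not apply to general convex functions. Theorem \ref{main} for all strictly convex $f$ would imply the conjecture of Erd\H{o}s and Hegyv\'ari that a convex set has nearly quadratically many differences.

Finally, the familiar extremal examples for Theorem \ref{main} are unbalanced, with one of $A$ and $f(A)$ an arithmetic progression. It would be interesting to know whether the exponent $3/2$ for $\max\{|A-A|,|A^2-A^2|\}$ can be improved, as Theorem \ref{second} shows it can with three variables.

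\end{document}
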